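\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}

\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{Mixing times of Cayley graphs beyond the diameter squared}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct cubic Cayley graphs of diameter $D$ on which the lazy random walk has total variation mixing time of order $D^2\log D$. This gives a negative answer to the question, listed by Levin and Peres, of whether every vertex-transitive graph of degree $\Delta$ mixes in time $O(\Delta D^2)$. We also show that the mixing time of a Cayley graph of bounded degree is not a quasi-isometry invariant: in a group of order $n$, adding a single generator which is the product of two old ones can multiply the mixing time by a constant times $\log\log n$. This settles the case left open by Hermon and Kozma.
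\end{abstract}

\section{Introduction}

Short paths in a graph force its spectral gap to be large, and a large spectral gap forces the random walk to converge quickly. The second implication loses a factor as large as the logarithm of the number of vertices. For graphs with a transitive symmetry group, it has been asked whether the bounds that paths give for the relaxation time hold for the mixing time with no loss at all. We answer two questions of this kind in the negative.

Let $G$ be a simple, connected, $\Delta$-regular graph on $n$ vertices. The \emph{lazy random walk} on $G$ stays in place with probability $1/2$ and otherwise moves to a uniformly chosen neighbor. If $P$ is its transition matrix and $\pi$ is the uniform distribution, its \emph{mixing time} is
\[
\tmix(G)=\min\{t: d(t)\le 1/4\},\qquad\text{where}\quad d(t)=\max_v\|P^t(v,\cdot)-\pi\|_{\TV}.
\]
We write $\lambda_1$ for the spectral gap of the normalized Laplacian. Generating sets $S$ of a group $\mathcal G$ are symmetric and omit the identity, and $\Cay(\mathcal G,S)$ has the edges $\{g,gs\}$ with $s\in S$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

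For arbitrary graphs, with $\mathrm{vol}(G)$ the sum of the degrees, Aksoy, Chung, Tait and Tobin found the sharp relation between the gap, the diameter and the volume.

\begin{theorem}[Aksoy, Chung, Tait, Tobin \cite{ACTT}]\label{thm:actt}
Every connected graph of diameter $D$ satisfies $\lambda_1\ge 4/(D\cdot\mathrm{vol}(G))$.
\end{theorem}

They showed that equality is approached by two well-connected graphs joined by a long path, in particular by the \emph{double kite}, in which both ends are cliques. Symmetry allows the volume to be replaced by a much smaller quantity.

\begin{theorem}[see Chung \cite{Chung}]\label{thm:chung}
Every connected vertex-transitive graph of degree $\Delta$ and diameter $D$ satisfies $\lambda_1\ge 1/(\Delta D^2)$.
\end{theorem}

It follows that $\tmix\le C\Delta D^2\log n$ for such graphs. The following is one of the open problems in the book of Levin and Peres \cite{LP}.

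\begin{question}\label{q:diam}
Is $\tmix(G)\le C\Delta D^2$ for every connected vertex-transitive graph $G$?
\end{question}

Our first main result shows that this fails in every degree $\Delta\ge3$.

\begin{theorem}\label{thm:diam}
For all integers $\Delta\ge 3$ and $D\ge 14$, there is a connected Cayley graph $G$ of degree $\Delta$ and diameter at most $D$ with
\[
\tmix(G)\ge c\,\Delta D^2\log(D\log\Delta).
\]
\end{theorem}

The path argument behind Theorem \ref{thm:chung} also shows that, for generating sets of bounded size, a bounded distortion of the word metric changes $\lambda_1$ by a bounded factor \cite{DSC1}. Hermon and Kozma \cite{HK} constructed quasi-isometric Cayley graphs whose mixing times differ by a factor of order at least $\log\log\log n$. Their degrees tend to infinity, which left the following open.

\begin{question}\label{q:qi}
Among Cayley graphs of bounded degree, is the order of the mixing time a quasi-isometry invariant?
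\end{question}

Our second main result shows that one extra generator can change it.

\begin{theorem}\label{thm:qi}
There are groups $\mathcal G$ of arbitrarily large order $n$, with generating sets $S$ and $S'=S\cup\{s_1s_2\}$, where $|S|\le C$ and $s_1,s_2\in S$, such that
\[
\tmix(\Cay(\mathcal G,S))\le C\log n
\qquad\text{and}\qquad
\tmix(\Cay(\mathcal G,S'))\ge c\log n\,\log\log n .
\]
\end{theorem}

Both constructions resemble the extremal graphs of \cite{ACTT}. In a double kite each end equilibrates quickly, and all further progress waits for the walk to cross the path. Our graphs can be viewed as many double kites sharing their paths. A route that is planned in advance can serve all of them in a few passes, so the diameter stays small. The random walk, however, removes only a constant fraction of the bias of each kite per crossing, and it must remove nearly all the bias from all of them. For cubic graphs the construction is as follows.

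\begin{definition}\label{def:cubic}
Let $a,b$ be distinct transpositions in $\Sym(3)$, and let $k\ge2$. The graph $G_k$ has vertices $(\eta,x)\in\Sym(3)^k\times\Z_{2k}$. We call $\eta_0,\dots,\eta_{k-1}$ the \emph{lamps}. The vertex $(\eta,x)$ is adjacent to $(\eta,x\pm1)$ and to one more vertex, obtained by replacing $\eta_x$ with $\eta_xa$ if $0\le x<k$, and by replacing $\eta_{x-k}$ with $\eta_{x-k}b$ if $k\le x<2k$.
\end{definition}

\begin{corollary}\label{cor:cubic}
The graph $G_k$ is a cubic Cayley graph. Its diameter $D$ lies between $k$ and $7k$, and $\tmix(G_k)=\Theta(D^2\log D)$.
\end{corollary}

\begin{remark}
Taking $D=14$ in Theorem \ref{thm:diam} gives Cayley graphs of bounded diameter with $\tmix\ge c\Delta\log\log\Delta$. Thus no function of $D$ can replace $D^2$ in Question \ref{q:diam}.
\end{remark}

\begin{remark}
Wreath products in which two lamp subgroups are operated from distant sites are due to earlier authors. They are the building blocks with which Brieussel and Zheng \cite{BZ} prescribe the speed and entropy of random walks on infinite groups, and counting crossings is also central to their analysis. Conditioning on the path of the lamplighter is standard \cite{HJ,PR}, as is the distinguishing statistic that produces a logarithm in product chains \cite{LP}.
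\end{remark}

We know of no earlier answer to either question. The mixing time is known to be $O(D^2)$ for Cayley graphs of bounded degree and moderate growth, by Diaconis and Saloff-Coste \cite{DSC2}. Breuillard and Tointon \cite{BT} showed that this covers all such graphs with $D\ge n^{\varepsilon}$. M\"unch and Salez \cite{MS} proved the bound in Question \ref{q:diam} under non-negative Ollivier curvature, which includes abelian groups. In the other direction, the lamplighter graph over a cycle has \emph{uniform} mixing time of order $D^3$, but its total variation mixing time is of order $D^2$ \cite{HJ,PR}. For non-transitive graphs of bounded degree, the sensitivity of the mixing time was established by Ding and Peres \cite{DP} and sharpened by Hermon and Peres \cite{HP}. Holroyd \cite{Hol} gave examples in which inserting an update into a fixed sequence of updates delays mixing, a phenomenon related to the one behind Theorem \ref{thm:qi}.

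Section \ref{sec:diam} contains two lemmas used for both results, followed by the proofs of Theorem \ref{thm:diam} and Corollary \ref{cor:cubic}. Theorem \ref{thm:qi} is proved in Section \ref{sec:qi}, and Section \ref{sec:conc} lists what remains open.

\section{Proof of Theorem \ref{thm:diam}}\label{sec:diam}

In all our graphs a vertex consists of a list of lamps and the position of a \emph{walker} on a cycle. The random walk $W_t$ starts at the identity. We lift the position of the walker to a process $X_t$ on $\Z$ with $X_0=0$. Its increments are independent, equal to $1$ or $-1$ with probability $1/(2\Delta)$ each, and otherwise zero.

Lamp $i$ can be changed only from sites in $i+k\Z$. Let $\sigma_1$ be the first time at which $X_t\in i+k\Z$, and let $\sigma_{l+1}$ be the first time after $\sigma_l$ at which $|X_t-X_{\sigma_l}|=k$. The steps between times $\sigma_l$ and $\sigma_{l+1}$ form the $l$th \emph{sojourn} of lamp $i$. During this sojourn, the lamp can be changed only from the single site $X_{\sigma_l}$. Let $N_i(t)$ be the number of $l$ with $\sigma_l\le t$.

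The first lemma is loosely analogous to the computation in \cite[Proposition 2]{ACTT}, which measures the flow between the two ends of a kite by a function that is linear along its path.

\begin{lemma}\label{lem:cross}
For every $i$ and $t$, we have $\E\,(N_i(t)-1)_+\le t/(\Delta k^2)$.
\end{lemma}

\begin{proof}
Both $X_t$ and $X_t^2-t/\Delta$ are martingales. By optional stopping,
\[
\sum_{l\ge1}\E\big(X_{\sigma_{l+1}\wedge t}-X_{\sigma_l\wedge t}\big)^2
=\frac1\Delta\sum_{l\ge1}\E\big(\sigma_{l+1}\wedge t-\sigma_l\wedge t\big)\le\frac t\Delta .
\]
Each of the $(N_i(t)-1)_+$ completed sojourns contributes $k^2$ to the sum on the left.
\end{proof}

The second lemma turns many small biases into a lower bound on the mixing time.

\begin{lemma}\label{lem:stat}
Let $M\ge2500$, and let $Y_1,\dots,Y_M:V(G)\to[-1,1]$ be independent with mean zero under $\pi$. Suppose that $Y_1(W_t),\dots,Y_M(W_t)$ are conditionally independent given a $\sigma$-field $\mathcal I$, with conditional means $m_i\ge0$. If
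\[
\Prob\big(m_i\ge M^{-1/4}\big)\ge \tfrac{19}{20}\qquad\text{for every } i,
\]
then $\tmix(G)>t$.
\end{lemma}

\begin{proof}
Let $Y=\sum_iY_i$. By Markov's inequality, with probability at least $9/10$ at least half of the $m_i$ are $M^{-1/4}$ or more. On this event $Y(W_t)$ has conditional mean at least $M^{3/4}/2$. Its conditional variance is at most $M$, and so is the variance of $Y$ under $\pi$. Chebyshev's inequality gives
\[
\Prob\big(Y(W_t)\ge M^{3/4}/4\big)\ge \frac9{10}-\frac{16}{\sqrt M},
\qquad
\pi\big(Y\ge M^{3/4}/4\big)\le\frac{16}{\sqrt M}.
\]
Hence $d(t)\ge 0.26$, and $d$ is non-increasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diam}]
Put
\[
k=\lfloor D/7\rfloor\ge2,\qquad r=\lfloor\log_2(\Delta-1)\rfloor\ge1,\qquad q=\Delta-2^r\ge1 .
\]
Let $\Gamma=\Sym(3)^r$, with subgroups $A=\langle a\rangle^r$ and $B=\langle b\rangle^r$. Let $g\mapsto\bar g$ be the automorphism of $\Gamma$ that exchanges $a$ and $b$ in every coordinate. The automorphism
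\[
\theta(\eta_0,\dots,\eta_{k-1})=(\overline{\eta_{k-1}},\eta_0,\dots,\eta_{k-2})
\]
of $\Gamma^k$ satisfies $\theta^{2k}=1$. So we may form $\Gamma^k\rtimes\Z_{2k}$, with $(\eta,x)(\eta',x')=(\eta\,\theta^x(\eta'),x+x')$. Let $G$ be the Cayley graph of $(\Gamma^k\rtimes\Z_{2k})\times\Z_q$ with the following generators: $\pm1\in\Z_{2k}$, the non-identity elements of $A$ placed in lamp $0$, and the nonzero elements of $\Z_q$. The factor $\Z_q$ serves only to make the degree equal to $2+(2^r-1)+(q-1)=\Delta$.

For $0\le i<k$, lamp $i$ can be multiplied on the right by any element of $A$ from position $i$, and by any element of $B$ from position $i+k$. Thus a single lamp sees cliques of size $2^r$ joined by paths of length $k$.

To bound the diameter, note that $\Sym(3)=\{1,a,b,ab,ba,aba\}$, so $\Gamma=ABA$. Move the walker through the positions $0,1,\dots,3k-1$, using at most one lamp generator at each. Every lamp is offered $A$, then $B$, then $A$, so any list of lamps can be produced in $6k-1$ steps. At most $k+1$ further steps set the coordinates in $\Z_{2k}$ and $\Z_q$. Hence $G$ is connected and has diameter at most $7k\le D$.

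We generate each step of the lazy walk by choosing an instruction. Each generator from $\Z_{2k}$ or $\Z_q$ is an instruction of probability $1/(2\Delta)$. With probability $2^r/(2\Delta)$ the instruction is to \emph{refresh}, that is, to multiply the available lamp by an independent uniform element of the available subgroup $A$ or $B$. With the remaining probability $1/2-1/(2\Delta)$, nothing happens. The sequence of instructions is the \emph{itinerary} $\mathcal I$. Given $\mathcal I$, the $M=kr$ coordinates $\eta_{i,j}\in\Sym(3)$ of the lamps are independent.

Let $\rho$ be the two-dimensional irreducible representation of $\Sym(3)$, and let $Y_{i,j}=\frac12\operatorname{tr}\rho(\eta_{i,j})$. Under $\pi$ these functions are independent and have mean zero. The matrices
\[
\Pi_a=\tfrac12(I+\rho(a)),\qquad \Pi_b=\tfrac12(I+\rho(b))
\]
are the orthogonal projections onto two lines meeting at angle $\pi/3$. At time $t$, the matrix $\E[\rho(\eta_{i,j})\mid\mathcal I]$ is a product of these projections, one for each refresh of lamp $i$. All factors from one sojourn are equal. So the product reduces to an alternating product of $N_i'\le N_i(t)$ factors. Its trace is $2$ if $N_i'=0$, and $4^{-\lfloor N_i'/2\rfloor}$ otherwise. In both cases
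\[
\E[Y_{i,j}(W_t)\mid\mathcal I]\ge 2^{-N_i(t)-1}.
\]

Suppose that $M\ge2^{16}$, and take $t=\lfloor\Delta k^2(\log_2M)/160\rfloor$. By Lemma \ref{lem:cross} and Markov's inequality, $N_i(t)\le1+\frac18\log_2M$ with probability at least $19/20$. The conditional mean is then at least $\frac14M^{-1/8}\ge M^{-1/4}$. Lemma \ref{lem:stat} gives
\[
\tmix(G)\ge\frac{\Delta k^2\log_2(kr)}{160}\ge c\,\Delta D^2\log(D\log\Delta).
\]
Only finitely many pairs $(\Delta,D)$ have $M<2^{16}$, and these are covered by decreasing $c$.
\end{proof}

When $\Delta=3$ we have $r=q=1$, and $G$ is the graph $G_k$. Its diameter is at least that of the cycle $\Z_{2k}$, which is $k$. To finish the proof of Corollary \ref{cor:cubic}, we show that the lower bound has the right order for these graphs.

We use the following observation, here and in the next section. Suppose that, given the itinerary, the lamps at time $t$ are independent with laws $\mu_i$ on a group $\Gamma$. Let $u_\Gamma$ be the uniform measure on $\Gamma$, and let $d_{\mathrm{cyc}}(t)$ be the total variation distance of the walker from uniform on its cycle. Replacing the lamps by independent uniform ones shows that
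\begin{equation}\label{eq:upper}
d(t)\le d_{\mathrm{cyc}}(t)+\E\min\Big\{1,\sum_i\|\mu_i-u_\Gamma\|_{\TV}\Big\}.
\end{equation}
If $\Delta$ is bounded and the cycle has length at most $4k$, then $d_{\mathrm{cyc}}(t)\le1/10$ for $t\ge Ck^2$.

\begin{proposition}
We have $\tmix(G_k)\le Ck^2\log k$.
\end{proposition}

\begin{proof}
If $N_i'\ge1$, the Fourier transform of $\mu_i$ vanishes at the sign character and has Hilbert--Schmidt norm $2^{1-N_i'}$ at $\rho$. By Plancherel's formula and Cauchy--Schwarz, $\|\mu_i-u_\Gamma\|_{\TV}\le2^{1-N_i'}$. This is trivially true for $N_i'=0$ as well.

From any position, the expected time to reach $i+k\Z$ and then complete two sojourns is at most $3\Delta k^2=9k^2$. Each of these sojourns contains a refresh of lamp $i$ with conditional probability at least $1/2$. If both do, then $N_i'$ increases. So, whatever the past, a block of $72k^2$ steps increases $N_i'$ with probability at least $\frac14-\frac18$. After $w$ blocks, $\E\,2^{-N_i'}\le(15/16)^w$. Now take $w=\lceil C\log k\rceil$ in \eqref{eq:upper}.
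\end{proof}

\section{Proof of Theorem \ref{thm:qi}}\label{sec:qi}

In Section \ref{sec:diam}, a bias survived each crossing because $\Pi_a\Pi_b\ne0$. We now use two ends whose projections are orthogonal, so that one crossing destroys the bias. Halfway between them we place some further generators. For $S$ these preserve the orthogonality, and for $S'$ they let a fraction of the bias through. The ends of the kites will be expanders, which we take from the following result (see also \cite[Section 11]{HLW}).

For an odd prime $p$, let $H=SL_2(\mathbb F_p)$ act on the projective line $\Omega$. Put $k=|\Omega|=p+1$, so that $|H|\le k^3$. For a group $F$, write $F\wr H=F^\Omega\rtimes H$.

\begin{theorem}[Alon, Lubotzky, Wigderson \cite{ALW}]\label{thm:alw}
There are constants $d_0$ and $\varepsilon_0>0$ such that, for infinitely many primes $p$, the group $\Z_2\wr H$ has a generating set $T$ with $|T|\le d_0$ whose Cayley graph satisfies $\lambda_1\ge\varepsilon_0$.
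\end{theorem}

From now on $p$ is a sufficiently large prime of this kind. Let $\iota=-I\in H$, a central involution that acts trivially on $\Omega$. Write each element of $T$ as $vh$ with $v\in\Z_2^\Omega$ and $h\in H$. Let $Q$ be the set of non-identity $v$ that occur, and let $R$ consist of $\iota$ and the non-identity $h$ that occur. Both sets are symmetric and of bounded size. Summing the inequality
\[
(\phi(g)-\phi(gvh))^2\le2(\phi(g)-\phi(gv))^2+2(\phi(gv)-\phi(gvh))^2
\]
over $g$, for any real function $\phi$ on the group, shows that $\Cay(\Z_2\wr H,Q\cup R)$ also has $\lambda_1\ge c$.

Let $F$ be the group of the eight signed $2\times2$ permutation matrices. In this section,
\[
a=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad b=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
so that $aba=-b$. The lamp group is $\Gamma=F\wr H$. Its subgroups
\[
\Gamma_0=\langle a\rangle\wr H,\qquad\Gamma_2=\langle -a\rangle\wr H,\qquad\Gamma_3=\langle b\rangle\wr H
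\]
are copies of $\Z_2\wr H$. For $j\in\{0,2,3\}$, let $S_j\subset\Gamma_j$ be the copy of $Q\cup R$. Fix $\omega_0\in\Omega$, and let $\beta_\pm\in F^\Omega$ be equal to $\pm b$ at $\omega_0$ and to the identity elsewhere. Put
\[
S_1=R\cup\{\beta_+,\beta_-\},\qquad S_1'=S_1\cup\{\iota\beta_+\}.
\]

Let $\mathcal G=\Gamma^{\Z_{4k}}\rtimes\Z_{4k}$, where $\Z_{4k}$ acts by shifting the lamps. Its order $n=4k(8^k|H|)^{4k}$ satisfies $\log n=\Theta(k^2)$. The set $S$ consists of $\pm1\in\Z_{4k}$ and, for $j=0,1,2,3$, the elements of $S_j$ placed in lamp $-jk$. Thus lamp $i$ can be multiplied on the right by an element of $S_j$ when the walker is at $i+jk$. Since $\Gamma_0,\Gamma_2,\Gamma_3$ generate $\Gamma$, the set $S$ generates $\mathcal G$. Define $S'$ in the same way with $S_1'$ in place of $S_1$. It has one more element than $S$, an involution which is the product of two elements of $S$.

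Let $\nu_j$ be the measure on $\Gamma$ that gives mass $1/2$ to the identity and spreads the rest uniformly over $S_j$. Let $\Delta$ be the degree of the Cayley graph. (When we discuss $S'$, the set $S_1$ is replaced by $S_1'$ throughout.) A step of the lazy walk consists of one of the following instructions:
\begin{itemize}
\item move left or right, with probability $1/(2\Delta)$ each;
\item wait, with probability $1/\Delta$;
\item perform an \emph{operation of type $j$}, with probability $|S_j|/\Delta$. This multiplies lamp $X_t-jk$ by an independent sample from $\nu_j$.
\end{itemize}
As before, the itinerary $\mathcal I$ records the instructions but not the samples, and the lamps are independent given $\mathcal I$.

For $j\in\{0,2,3\}$, let $u_j$ be the uniform measure on $\Gamma_j$. The nontrivial eigenvalues of convolution by $\nu_j$ on $\Gamma_j$ lie in $[0,e^{-c}]$, and $|\Gamma_j|\le2^kk^3$. So there is a constant $C_0\ge4$ such that
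\begin{equation}\label{eq:ends}
\|\nu_j^{*J}-u_j\|_{\TV}\le|\Gamma_j|^{1/2}e^{-cJ}\le e^{-k}\qquad\text{whenever } J\ge C_0k .
\end{equation}

We begin with the upper bound. Call a stretch of the itinerary starting at $x\in\Z$ a \emph{sweep} if it has two properties. First, the walker always stays less than $k$ below its running maximum over the stretch. Second, it performs at least $C_0k$ operations of each type at each of the sites $x,x+1,\dots,x+7k-1$.

\begin{lemma}\label{lem:sweep}
With probability at least $c$, the itinerary begins with a sweep of at most $Ck^2$ steps.
\end{lemma}

\begin{proof}
Put $h=\lfloor k/3\rfloor$ and $L=\lceil16C_0k\rceil\ge64h$. We first consider only the moves, which form a simple random walk on $\Z$. Let $Z_y$ be the number of moves from $y$ to $y+1$ in its first $L$ excursions from $0$. Then $Z_0$ is binomial with parameters $L$ and $1/2$. By the strong Markov property, $(Z_y)_{y\ge0}$ is a branching process with geometric offspring of mean $1$ and variance $2$, as in \cite{Knight}. It is therefore a martingale with $\operatorname{Var}Z_h=L/4+hL\le2hL$. Kolmogorov's inequality gives
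\[
\Prob\big(L/4\le Z_y\le3L/4\text{ for all }0\le y\le h\big)\ge1-32h/L\ge1/2 .
\]
Given such values $Z_0,\dots,Z_h$, there are at most $L$ excursions below $0$ and at most $L$ excursions above $h$. Each of them independently reaches distance $h$ from its starting point with probability $1/h$. After its $L$th return to $0$, the walk hits $h$ before $-h$ with probability $1/2$. So, with probability at least $\frac14(1-1/h)^{2L}\ge c$, the walk completes a \emph{stage}: it goes from $0$ to $h$ inside $(-h,2h)$, and leaves each site of $[0,h]$ at least $L/4$ times.

With probability bounded below, the walk completes $22$ successive translated stages. It then never falls $3h\le k$ below its running maximum, and it leaves each site of $[0,22h]\supset[0,7k)$ at least $L/4$ times.

Given the moves, each stay at a site independently contains an operation of type $j$ with probability $|S_j|/(|S_j|+1)\ge1/2$. By Hoeffding's inequality, with conditional probability at least $1-28ke^{-L/32}$, each site of $[0,7k)$ receives at least $L/16\ge C_0k$ operations of each type. Hence, with probability at least some constant $c_0>0$, a sweep is completed before the walker exits $(-k,9k)$. The exit time has mean $9\Delta k^2$, so it exceeds $18\Delta k^2/c_0$ with probability at most $c_0/2$.
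\end{proof}

\begin{claim}\label{cl:upper}
$\tmix(\Cay(\mathcal G,S))\le Ck^2$.
\end{claim}

\begin{proof}
Let $\alpha$ and $\alpha'$ be the uniform measures on $\langle a\rangle^\Omega$ and $\langle-a\rangle^\Omega$, and let $u_H$ be the uniform measure on $H$. Every element of $H$ normalizes $\langle a\rangle^\Omega$. Conjugation by an element of $\langle a\rangle^\Omega$ either fixes or exchanges $\beta_+$ and $\beta_-$, and these have equal mass under $\nu_1$. It follows that $\alpha*\nu_1=\nu_1*\alpha$. We also have $u_0=u_H*\alpha$ and $u_2*u_3=\alpha'*u_3$. Finally, each element of $F$ has a unique expression in $\langle a\rangle\langle-a\rangle\langle b\rangle$, so $\alpha*\alpha'*u_3=u_\Gamma$. Therefore, for every $J\ge0$,
\begin{equation}\label{eq:exact}
u_0*\nu_1^{*J}*u_2*u_3=u_H*\nu_1^{*J}*\alpha*\alpha'*u_3=u_\Gamma .
\end{equation}

Suppose that the itinerary up to time $t$ contains a sweep starting at $x$. Represent a given lamp by an integer $i\in[x,x+4k)$. The sweep visits the sites of $i+k\Z$ in non-decreasing order. So the conditional law $\mu_i$ is a convolution containing a consecutive factor
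\[
\nu_0^{*J_0}*\nu_1^{*J_1}*\nu_2^{*J_2}*\nu_3^{*J_3},\qquad J_0,\dots,J_3\ge C_0k .
\]
By \eqref{eq:ends} and \eqref{eq:exact}, this factor is within $3e^{-k}$ of $u_\Gamma$. Convolution on either side does not increase the distance to $u_\Gamma$, so $\sum_i\|\mu_i-u_\Gamma\|_{\TV}\le12ke^{-k}$.

Apply Lemma \ref{lem:sweep} to a large constant number of disjoint blocks of time. For some $t\le Ck^2$, a sweep has occurred with probability at least $9/10$, and $d_{\mathrm{cyc}}(t)\le1/10$. Then \eqref{eq:upper} gives $d(t)\le\frac1{10}+\frac1{10}+12ke^{-k}<\frac14$.
\end{proof}

For the rest of the section we work with $S'$. Let $\rho$ be the orthogonal representation of $\Gamma$ on functions $\phi:\Omega\to\mathbb R^2$ given by
\[
(\rho(v)\phi)(\omega)=v_\omega\phi(\omega)\quad(v\in F^\Omega),\qquad
(\rho(h)\phi)(\omega)=\phi(h^{-1}\omega)\quad(h\in H).
\]
Put $M_j=\sum_g\nu_j(g)\rho(g)$. Let $f_1$ and $f_2$ be the constant functions whose values are the standard basis vectors $e_1$ and $e_2$, and put $f=f_1+f_2$. Inequalities between vectors or matrices are entrywise.

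\begin{lemma}\label{lem:leak}
The matrices $M_0,\dots,M_3$ are non-negative, with $M_0f_1=f_1$ and $M_2f_2=f_2$. Moreover, there are constants $c_1\in(0,1/4]$ and $C_1>0$ such that, with
\[
\gamma(J)=c_1\min\{1,J/k\}\,e^{-C_1J/k},
\]
the following hold for $j\in\{1,3\}$, $J\ge\sqrt k$ and $0\le J'\le J$:
\[
M_j^Jf_1\ge\gamma(J)f,\qquad M_j^Jf_2\ge\gamma(J)f,\qquad M_j^{J'}f\ge\gamma(J)f .
\]
\end{lemma}

\begin{proof}
For $j\in\{0,2,3\}$, each element of $S_j$ acts as a permutation matrix or as a diagonal matrix with entries $\pm1$. Since $\nu_j$ gives mass $1/2$ to the identity, $M_j\ge0$. The group $\Gamma_0$ fixes $f_1$, the group $\Gamma_2$ fixes $f_2$, and the group $\Gamma_3$ fixes $f$.

The orthogonal projection of $f_1$ onto the $\Gamma_3$-invariant vectors is $f/2$. By the spectral gap of $\nu_3$, we have $\|M_3^Jf_1-f/2\|_2\le\sqrt k\,e^{-cJ}\le1/4$ for $J\ge\sqrt k$. The same holds for $f_2$. This proves the inequalities for $j=3$.

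Now let $j=1$, and put $s=|S_1'|=|R|+3$. The matrix $\rho(\beta_+)+\rho(\beta_-)+\rho(\iota\beta_+)$ acts as $b$ at $\omega_0$ and as $3I$ at every other point. Hence
\[
M_1=\frac1{2s}\sum_{h\in R}\rho(h)+\frac{s+3}{2s}\,\Lambda,
\]
where $\Lambda$ acts as $y=(sI+b)/(s+3)$ at $\omega_0$ and as the identity elsewhere. In particular, $M_1\ge0$.

Consider the chain $K$ on $\Omega$ that moves from $\omega$ to $h^{-1}\omega$ with probability $1/(2s)$ for each $h\in R$, and \emph{pauses} with probability $(s+3)/(2s)$. Let $U_J$ be its number of pauses at $\omega_0$ in $J$ steps. Expanding the power, we obtain
\begin{equation}\label{eq:FK}
(M_1^Jf_\ell)(\omega)=\E_\omega\big[y^{U_J}e_\ell\big]\qquad(\ell=1,2).
\end{equation}

The chain $K$ is symmetric and lazy. Up to a bounded change of speed, it is the image of the walk on $\Cay(\Z_2\wr H,Q\cup R)$ under $vh\mapsto h^{-1}\omega_0$. So it has spectral gap at least $c$, and $|K^t(\omega,\omega_0)-1/k|\le e^{-ct}$. Summing over $t<J$ gives $\E_\omega U_J\le C+J/k$ for all $\omega$ and $J$. The Markov property at the first pause at $\omega_0$ then gives
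\[
\E_\omega[U_J\mid U_J\ge1]\le C+J/k .
\]
If $J\ge\sqrt k$, then $K^t(\omega,\omega_0)\ge1/(2k)$ for $t\ge J/2$, and so $\E_\omega U_J\ge J/(10k)$. Consequently
\[
\Prob_\omega(U_J\ge1)\ge\frac{J/(10k)}{C+J/k}\ge c\min\{1,J/k\}.
\]

When $U\ge1$, every entry of $y^U$ is at least $(s+3)^{-U}$. By Jensen's inequality, both entries of \eqref{eq:FK} are at least $c\min\{1,J/k\}(s+3)^{-C-J/k}$. For every $U\ge0$, both entries of $y^U(e_1+e_2)$ are at least $(s+3)^{-U}$. So Jensen's inequality also gives $M_1^{J'}f\ge(s+3)^{-C-J/k}f$. Since $s$ is bounded, the lemma follows.
\end{proof}

\begin{claim}\label{cl:lower}
$\tmix(\Cay(\mathcal G,S'))\ge ck^2\log k$.
\end{claim}

\begin{proof}
We apply Lemma \ref{lem:stat} with $M=4k$ and
\[
Y_i=\frac{\langle f,\rho(\eta_i)f\rangle}{2k}\in[-1,1].
\]
These functions are independent under $\pi$. They have mean zero because $\rho(\Gamma)$ contains the negative of the identity.

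Fix a lamp $i$. Let $J_l$ be the number of operations performed on it in its $l$th sojourn, and let $j_l$ be their type. Consecutive types differ by $\pm1$ modulo $4$, so they alternate in parity. With $N=N_i(t)$, the conditional mean of $Y_i(W_t)$ is
\[
m_i=\frac1{2k}\big\langle f,\;M_{j_1}^{J_1}\cdots M_{j_{N-1}}^{J_{N-1}}M_{j_N}^{J'}f\big\rangle\ge0,
\]
where $J'\le J_N$ counts the operations of the last sojourn up to time $t$. If $N=0$, then $m_i=1$.

Suppose that $J_1,\dots,J_N\ge\sqrt k$, and apply the factors from right to left using Lemma \ref{lem:leak}. A factor of even type sends $f$ to a vector that dominates $f_1$ or $f_2$. A completed factor of odd type sends each of $f_1,f_2$ to a vector that dominates $\gamma(J_l)f$. If the last factor has odd type, it sends $f$ to a vector that dominates $\gamma(J_N)f$. As all the matrices are non-negative,
\begin{equation}\label{eq:prod}
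m_i\ge\frac12\prod_{l=1}^N\gamma(J_l).
\end{equation}

At the site of a sojourn of type $j$, an operation of that type is $|S_j|$ times as likely as a move. After a move, the walker ends the sojourn before returning with probability $1/k$. So, given the past at time $\sigma_l$, the variable $J_l$ is geometric on $\{0,1,\dots\}$ with mean $|S_{j_l}|k$. In particular, it takes each value with probability at most $1/k$. It follows that $\Prob(J_l<\sqrt k)\le2/\sqrt k$, and that
\[
\E\Big[\log\frac1{\gamma(J_l)};\,J_l\ge1\Big]\le\log\frac1{c_1}+\frac1k\sum_{J=1}^k\log\frac kJ+\frac{C_1\E J_l}{k}\le C_2
\]
for a constant $C_2$.

Put $N_0=\lfloor(\log k)/(480C_2)\rfloor$ and $t=\lfloor\Delta k^2N_0/60\rfloor$. For large $k$, each of the following events has probability at most $1/60$:
\begin{itemize}
\item $N>N_0$, by Lemma \ref{lem:cross};
\item $J_l<\sqrt k$ for some $l\le N_0$, by a union bound;
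\item $\sum_{l\le N_0,\,J_l\ge1}\log(1/\gamma(J_l))>60C_2N_0$, by Markov's inequality.
\end{itemize}
If none of them occurs, then \eqref{eq:prod} gives $m_i\ge\frac12k^{-1/8}\ge(4k)^{-1/4}$. By Lemma \ref{lem:stat}, the mixing time exceeds $t$.
\end{proof}

Since $\log n=\Theta(k^2)$, Claims \ref{cl:upper} and \ref{cl:lower} prove Theorem \ref{thm:qi}.

\section{Problems and remarks}\label{sec:conc}

We have shown that neither the diameter-squared bound nor quasi-isometry invariance passes from the relaxation time to the mixing time, even for Cayley graphs of bounded degree. We have not determined the largest possible failure in either case.

\begin{itemize}
\item The maximum mixing time of a cubic vertex-transitive graph of diameter at most $D$ lies between $cD^2\log D$ and $CD^3$. Which order is correct? The graphs of Theorem \ref{thm:diam} are consistent with the bound $\tmix\le C\Delta D^2\log\log n$.

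\item For Cayley graphs of bounded degree, the change in mixing time under a quasi-isometry can be of order $\log\log n$. It is at most of order $\log n$, since the relaxation times are comparable. Can it be a power of $\log n$?

\item Adding $\iota\beta_-$ to $S_1'$ restores the symmetry used in \eqref{eq:exact}, and the proof of Claim \ref{cl:upper} applies again. So one added generator can also speed up mixing by a factor of order at least $\log\log n$. In both directions, fast mixing comes from an exact cancellation. Is there an example of bounded degree in which both orders of magnitude persist under small changes of the weights on the generators?
\end{itemize}

\end{document}
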